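\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sF}{\mathsf F}
\newcommand{\sK}{\mathsf K}
\newcommand{\tK}{\widetilde{\mathsf K}}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
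\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\xa}{\mathsf a}
\newcommand{\xb}{\mathsf b}
\newcommand{\xc}{\mathsf c}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}

\begin{document}

\begin{center}
\textbf{\Large XXZ chains with arbitrary spin: Derivation of generalized\\[3pt]
hydrodynamics from the Yang--Baxter algebra}

\vspace{18pt}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Euler-scale dynamics of the homogeneous integrable XXZ chain of arbitrary spin is determined for every anisotropy $\Delta\ge1$, including the isotropic Heisenberg chain. We prove that the densities of Bethe strings evolve according to generalized hydrodynamics at all macroscopic times. The only assumption is that the conserved charges obey a law of large numbers at time zero. The initial state may be pure and far from local equilibrium, and its profile may be discontinuous. In particular, the conjectured solution of the partitioning protocol holds for any two ergodic states. The string hypothesis is not used. We first show that the fused charges are additive up to an error bounded in operator norm, and that they define nonnegative densities of strings and holes in every state. We then use off-diagonal elements of a reducible monodromy matrix to build conserved operators which record the positions of the strings. Their conservation is the integrated form of the hydrodynamic equations. The result also holds on periodic and antiperiodic rings.
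\end{abstract}

\section{Introduction}

This paper deals with the unitary dynamics of the homogeneous integrable XXZ chains of spin $m/2$, $m\ge1$, in the regime $\Delta\ge1$. The spin-$1/2$ Heisenberg chain is the case $m=\Delta=1$.

Much is known about the spectrum of such chains at finite size. For generic inhomogeneities and antiperiodic boundary conditions, Niccoli and Terras \cite{NT} constructed all eigenstates by separation of variables and proved the completeness of the corresponding Bethe equations. Their motivation was to gain access to the homogeneous and thermodynamic limits, and from there to the dynamics. This last step is difficult even when the spectrum is known, since a nonequilibrium state is spread over exponentially many eigenstates.

There is a precise conjecture for the dynamics at large scales, called \emph{generalized hydrodynamics} (GHD). It is due to Bertini, Collura, De~Nardis and Fagotti \cite{BCDF} and to Castro-Alvaredo, Doyon and Yoshimura \cite{CDY}; the regime $\Delta>1$ is treated in \cite{PDCBF}. Near the site $Lx$ and at time $Lt$, with $L\to\infty$, the chain is described by densities $\rho_n(\la,x,t)$ and $\rho^h_n(\la,x,t)$ of $n$-strings and of holes with rapidity $\la$. They should satisfy
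\begin{equation}\label{ghd}
\partial_t\rho_n+\partial_x(v_n\rho_n)=0,\qquad n\ge1,
\end{equation}
where the total densities $\rho_n^t=\rho_n+\rho_n^h$ and the effective velocities $v_n$ obey
\begin{align}
\rho^t_n&=\delta_{n,m}\,s+s*(\rho^h_{n-1}+\rho^h_{n+1}),\label{bt}\\
v_n\rho^t_n&=\delta_{n,m}\,s'+s*(v_{n-1}\rho^h_{n-1}+v_{n+1}\rho^h_{n+1}).\label{veff}
\end{align}
Here $s$ is the usual kernel of the thermodynamic Bethe ansatz \cite{Tak}, recalled in Section~\ref{sec-model}. The physical derivation of these equations rests on the string hypothesis, on local relaxation to generalized Gibbs ensembles, and on a formula for the mean currents.

Some of these ingredients have been examined separately. The current formula was obtained for Bethe states at finite size in \cite{BPP,Poz}. The quasilocal charges attached to the fused transfer matrices were found by Ilievski, Medenjak and Prosen \cite{IMP}, with locality understood in Hilbert--Schmidt norm. They were related to the string densities, under the string hypothesis, in \cite{IQDB}. The equation \eqref{ghd} itself is linearized by a state-dependent change of coordinates \cite{DSY}. H\"ubner and Doyon \cite{HD} turned it into a fixed-point problem for height functions and proved well-posedness under a contraction condition. Convergence of the microscopic dynamics to GHD has been proved for several classical systems: hard rods \cite{BDS}, the box-ball system \cite{CS} and, recently, the Toda lattice \cite{AN}. Steps towards a derivation for the Lieb--Liniger gas were taken in \cite{DH}. We know of no derivation of \eqref{ghd} from the Schr\"odinger equation of the Heisenberg chain.

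Our aim is to give such a derivation. We first construct the densities $\rho_n,\rho_n^h$ in an arbitrary state and prove that they are nonnegative (Theorem~\ref{th-dens}). We then prove that, if they have a deterministic profile at time zero, they have one at every macroscopic time, and that it solves \eqref{ghd}--\eqref{veff} (Theorem~\ref{th-main}). The profile is characterized as the unique solution of a fixed-point problem, which is the XXZ form of the one in \cite{HD}.

The proof uses neither eigenstates nor local relaxation. A product of two fused monodromy matrices becomes block triangular at the fusion point; this doubled matrix is also the basic tool of \cite{IMP,IQDB}. We show that its off-diagonal block $\sZ(\la)$ behaves like a creation operator for an $n$-string, in the sense that $\sZ^\dagger\sZ$ counts holes. Like the operators of \cite{Pro}, it commutes with the Hamiltonian up to boundary terms. The contribution to $\sZ(\la)$ of the sites near $Lx$ oscillates in $\la$ with a frequency $L\theta$, where $\theta$ is the linearizing coordinate of \cite{DSY}. The Fourier spectrum of $\sZ$ is therefore the distribution of holes in that coordinate, and its conservation integrates \eqref{ghd}. It plays the role that the slot decomposition \cite{FNRW} plays for the box-ball system in \cite{CS}.

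\section{The integrable XXZ chain and its fused monodromy matrices}\label{sec-model}

For $\Delta=\cosh\eta>1$, $\eta>0$, we put $[\la]=\sin\la$ and $\T=\R/\pi\Z$. For $\Delta=1$ we put $\eta=1$, $[\la]=\la$ and $\T=\R$. Functions on $\T$ are regarded as functions on $\R$, and a prime denotes $\partial_\la$. Define
\begin{equation}
b_l(\la)=\frac{[i\eta l/2-\la]}{[i\eta l/2+\la]},\qquad
\chi_n=\prod_{j=1}^{\min(n,m)}(-b_{n+m+1-2j}),\qquad
a_n=\frac{\chi_n'}{2\pi i\,\chi_n}.
\end{equation}
We write $s*f$ for the convolution over $\R$ of $f$ with $1/(2\eta\cosh(\pi\la/\eta))$. This kernel has integral $1/2$ and Fourier transform $1/(2\cosh(\eta k/2))$. Since the latter has no zeros, $s*$ is injective on $L^\infty$. As a source term in \eqref{bt}, \eqref{veff} and \eqref{an}, $s$ denotes the same kernel, periodized if $\Delta>1$.

The function $b_l'/(2\pi i b_l)$ is the Poisson kernel on $\T$ with Fourier transform $e^{-l\eta|k|/2}$. Hence, for $n\ge1$,
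\begin{equation}\label{an}
a_n>0,\qquad \int_\T a_n\le m,\qquad |a_n'|\le\frac2\eta\, a_n,\qquad
a_n-s*(a_{n-1}+a_{n+1})=\delta_{n,m}\,s .
\end{equation}
All densities and charges with index $n=0$ are zero.

Let $V_n$ be the unitary spin-$n/2$ module of $U_q(\mathfrak{sl}_2)$ with $q=e^\eta$, or of $\mathfrak{sl}_2$ if $\Delta=1$. It has an orthonormal basis $\ket p$, $0\le p\le n$, with $S^z\ket p=(n/2-p)\ket p$. We use the fused $R$-matrices $R^{nk}=P\check R^{nk}$ on $V_n\otimes V_k$ in the homogeneous gradation, $P$ being the permutation of the factors. They preserve the total weight and satisfy the Yang--Baxter equation
\[
R_{12}(\la-\mu)R_{13}(\la)R_{23}(\mu)=R_{23}(\mu)R_{13}(\la)R_{12}(\la-\mu).
\]
We shall need three further standard properties \cite{KRS,Jim,KR,CP}.

\begin{itemize}
\item[(R1)] \emph{Spectral decomposition.} One has
\[
\check R^{nk}(\la)=\sum_{j=0}^{\min(n,k)}r_j(\la)\,U_j,\qquad r_j=\prod_{l=0}^{j-1}b_{n+k-2l}.
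\]
The constant map $U_j$ is an isometry from the Clebsch--Gordan component $V_{n+k-2j}$ of $V_n\otimes V_k$ onto that of $V_k\otimes V_n$, and it vanishes on the other components. Moreover $U_0\ket{0,0}=\ket{0,0}$. If $n=k$, the $U_j$ are the orthogonal projectors.

\item[(R2)] \emph{Fusion.} Let $e_0$ be the unit singlet vector in $V_n\otimes V_n$. On $V_n\otimes V_n\otimes V_m$, the product $R^{nm}_{13}(\la+i\eta/2)R^{nm}_{23}(\la-i\eta/2)$ acts on $e_0\otimes V_m$ as the scalar $\chi_n(\la)$. A weight-preserving isomorphism $(V_n\otimes V_n)/\mathbb Ce_0\simeq V_{n-1}\otimes V_{n+1}$, independent of $\la$, turns its action on the quotient into $R^{n-1,m}_{13}(\la)R^{n+1,m}_{23}(\la)$.

\item[(R3)] \emph{Spin flip.} For a suitable real constant $c$, conjugation by $e^{ic\la S^z}\otimes1$ makes $R^{nk}(\la)$ invariant under the flip of both spins. This symmetric gauge is the one used in \cite{NT}.
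\end{itemize}
By (R1), $R(\la)$ is analytic and invertible for $|\Im\la|<\eta$, and $R(\la)^\dagger=R(\bar\la)^{-1}$.

Each site of $\Z$ carries a copy of $V_m$, and we call $\ket0$ the up state. For a finite interval $I=[i,j]$ with state space $\cH_I$, the monodromy matrix and the Hamiltonian are
\begin{equation}
\sM_{n,I}(\la)=R^{nm}_{\xa j}(\la)\cdots R^{nm}_{\xa i}(\la),\qquad
H_I=\sum_{l=i}^{j-1}h_{l,l+1},\qquad h=-i(\check R^{mm})'(0),
\end{equation}
where $\xa$ labels an auxiliary space $V_n$. The operator $h$ is self-adjoint and annihilates $\ket{0,0}$. For $m=1$ it equals, up to a telescoping term,
\[
-\frac1{2\sinh\eta}\big(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\Delta(\sigma^z\otimes\sigma^z-1)\big),
\]
with $\sinh\eta$ replaced by $1$ if $\Delta=1$. Both signs of time are allowed below, so the overall sign of $h$ is immaterial. We write $\sN_I=\sum_{l\in I}(m/2-S^z_l)$ for the number of spin deviations in $I$.

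We use the Lieb--Robinson bound in the following form \cite{LR,NOS}. There is a constant $v_*$, which we take larger than $2/\eta$, such that
\begin{equation}\label{LR}
\big\|e^{i\tau H_\Lambda}Oe^{-i\tau H_\Lambda}-e^{i\tau H_{\Lambda_0}}Oe^{-i\tau H_{\Lambda_0}}\big\|
\le C|I|\,\|O\|\,e^{v_*|\tau|-\operatorname{dist}(I,\Lambda\setminus\Lambda_0)}
\end{equation}
for intervals $I\subset\Lambda_0\subset\Lambda$ and $O$ supported in $I$. In particular, the dynamics of the infinite chain exists. The state $\omega$ evolved for a time $\tau$ is denoted by $\omega^\tau$.

\section{Construction of the string densities in an arbitrary state}\label{sec-dens}

For real $\la$ the monodromy matrix is unitary. Its two time-delay operators, in the sense of \cite{Smi}, and their partial trace are
\begin{equation}
\sK_{n,I}=\frac{\sM_{n,I}^{-1}\sM'_{n,I}}{2\pi i},\qquad
\tK_{n,I}=\frac{\sM'_{n,I}\sM_{n,I}^{-1}}{2\pi i},\qquad
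\sX_{n,I}(\la)=\frac{\tr_{V_n}\tK_{n,I}(\la)}{n+1}.
\end{equation}
We call the self-adjoint operator $\sX_{n,I}(\la)$ on $\cH_I$ a \emph{charge}.

For a bounded real interval $I$ and an integer $L\ge1$, let $LI$ stand for $(LI)\cap\Z$. Consider the $C^*$-algebra of bounded sequences of observables indexed by $L$, modulo the sequences which tend to zero in norm (compare \cite{RW}). Let $\fM$ be the unital $C^*$-subalgebra generated by the sequences $L^{-1}\sX_{n,LI}(\la)$.

\begin{theorem}\label{th-dens}
The algebra $\fM$ is commutative and separable. Each of its characters has the form
\[
L^{-1}\sX_{n,LI}(\la)\longmapsto\int_IX_n(\la,x)\,dx,
\]
where each $X_n$ is bounded, nonnegative and Lipschitz in $\la$. There are unique bounded functions $\rho_n^h,\rho_n$ such that
\begin{equation}\label{duality}
X_n=s*(a_n-\rho_n^h),\qquad \rho^t_n\equiv\rho_n+\rho_n^h=a_n-X_{n-1}-X_{n+1},
\end{equation}
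and they satisfy $\rho_n\ge0$ and $\rho_n^h\ge0$ almost everywhere.
\end{theorem}

A character $X=(X_n)$ will be called a \emph{profile}. By \eqref{an} and \eqref{duality}, every profile satisfies \eqref{bt} and
\begin{equation}\label{Xrho}
X_n=s*(\rho_n+X_{n-1}+X_{n+1}),\qquad \int_\T X_n(\la,x)\,d\la\le \frac m2 .
\end{equation}
We say that a sequence of states $(\omega_L)$ \emph{has the profile} $X$ if, for all $n,\la,I$,
\begin{equation}\label{lln}
\lim_{L\to\infty}\omega_L\Big(\Big(L^{-1}\sX_{n,LI}(\la)-\int_IX_n(\la,x)\,dx\Big)^2\Big)=0 .
\end{equation}
Whenever all the $L^{-1}\sX_{n,LI}(\la)$ converge to constants in this sense, the limit of $\omega_L$ is a character of $\fM$, so that $(\omega_L)$ has a profile.

\begin{rem}\label{rem-ex}
By \eqref{blocks} below, the charges are approximated in norm by spatial averages of local observables. A law of large numbers for such averages therefore implies \eqref{lln}. This covers the product states $\bigotimes_j\varrho(j/L)$ with $\varrho$ a piecewise continuous density matrix. It also covers states which agree, on each of finitely many macroscopic intervals covering the line, with a state ergodic under some translation. N\'eel states, dimer states and Gibbs states of translation-invariant finite-range Hamiltonians \cite{Ara} can all be used.
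\end{rem}

\begin{rem}\label{rem-T}
Let $\mathsf T(\la)$ be a periodic or antiperiodic transfer matrix on $I$ with auxiliary space $V_n$. By \eqref{scalar} below, $\mathsf T'=2\pi i\,\sX_{n,I}\mathsf T+O(1)$. On a unit eigenvector with eigenvalue $\mathsf t(\la)$, the charge thus acts as $\mathsf t'/(2\pi i\,\mathsf t)$ up to $O(1/|\mathsf t|)$. These logarithmic derivatives are the charges of \cite{IMP,IQDB}, and \eqref{duality} is the string-charge duality of \cite{IQDB}. Since $R^{mm}(0)=P$, one also has $H_I=2\pi\sX_{m,I}(0)+O(1)$, so the energy density is $2\pi X_m(0,x)$.
\end{rem}

The proof of Theorem~\ref{th-dens} relies on two lemmas. In these, $I$ and $J$ are intervals of $\Z$, and $I<J$ means that $J$ immediately follows $I$. The symbol $O(\cdot)$ refers to the operator norm. Constants may depend on the spins and on test functions, but not on the intervals or on the real spectral parameters. The index $n$ is often omitted.

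\begin{lemma}\label{lem-charge}
For real $\la,\mu$ and any integer $\ell\ge1$,
\begin{gather}
\sK_I=\sX_I+O(1),\qquad \tK_I=\sX_I+O(1),\label{scalar}\\
\sX_{I\cup J}=\sX_I+\sX_J+O(1)\quad\text{if } I<J,\qquad
0\le\sX_I\le C|I|,\qquad \sX_I'=O(|I|),\label{add}\\
\sX_I=\frac1\ell\sum_{j\in I}\sX_{[j,j+\ell)}+O\Big(\frac{|I|}\ell+\ell\Big),\label{blocks}\\
\sX_I\le C\big(|I|/\ell+\ell+\ell\,\sN_I\big),\label{dilute}\\
[\sX_{k,I}(\mu),\sM_{n,J}(\la)]=O(1)\quad\text{for all } I,J.\label{comm}
\end{gather}
\end{lemma}

\begin{proof}
Take two copies $\xa,\xb$ of $V_n$. The Yang--Baxter equation gives
\begin{equation}\label{RTT}
\check R^{nn}(\la-\mu)\,\sM_\xa(\la)\sM_\xb(\mu)=\sM_\xa(\mu)\sM_\xb(\la)\,\check R^{nn}(\la-\mu),
\end{equation}
with $\check R^{nn}(0)=1$. Differentiate in $\la$ at $\la=\mu$, then multiply by $\sM_\xa^{-1}$ on the left and by $\sM_\xb^{-1}$ on the right. With $r=(\check R^{nn})'(0)$, this yields
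\[
2\pi i\,(\sK_\xa-\tK_\xb)=\sM_\xb\, r\,\sM_\xb^{-1}-\sM_\xa^{-1}r\,\sM_\xa .
\]
By unitarity the right-hand side has norm at most $2\|r\|$. The normalized trace over $\xb$ gives the first relation in \eqref{scalar}, and the second one follows.

If $I<J$, then $\sM_{I\cup J}=\sM_J\sM_I$, so that
\begin{equation}\label{cocycle}
\sK_{I\cup J}=\sK_I+\sM_I^{-1}\sK_J\sM_I .
\end{equation}
Additivity follows from \eqref{scalar}, since $\sX_J$ commutes with $\sM_I$. For a single site, (R1) shows that $0\le\sK_j\le C$. Hence $\sK_I$, $\tK_I=\sM_I\sK_I\sM_I^{-1}$ and $\sX_I$ all lie between $0$ and $C|I|$. For $J=\{j\}$, the derivative of the last term of \eqref{cocycle} is
\[
\sM_I^{-1}\big(\sK_j'+2\pi i\,[\sK_j,\tK_I-\sX_I]\big)\sM_I=O(1).
\]
Thus $\tK_I'=\sM_I\sK_I'\sM_I^{-1}=O(|I|)$, which completes the proof of \eqref{add}.

To get \eqref{blocks}, cut $I$ into blocks of length $\ell$ and two shorter end pieces, apply \eqref{add}, and average over the $\ell$ positions of the cuts. The matrix $\sM_J(\la)$ fixes the vector with all spins up, including the auxiliary one, so $\sK_J$ annihilates it. By \eqref{scalar}, $\sX_J$ is $O(1)$ on the kernel of $\sN_J$. It commutes with $\sN_J$, hence $\sX_J\le C+C|J|\sN_J$. Inserting this bound for the blocks contained in $I$ gives \eqref{dilute}.

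Finally, let $\xc$ be an auxiliary space $V_k$ and put $\sA=\sM_{n,I}(\la)$. Then $\mathcal R\,\sM_\xc(\mu)\sA=\sA\,\sM_\xc(\mu)\mathcal R$ with the numerical matrix $\mathcal R=R^{kn}(\mu-\la)$. Write $\tK_\xc(\mu)=\sX_{k,I}(\mu)+E$ with $E=O(1)$, and differentiate in $\mu$:
\begin{equation}\label{commexact}
2\pi i\,[\sX_{k,I}(\mu),\sA]
=\Big(\sA\,(2\pi iE\,\sM_\xc\mathcal R+\sM_\xc\,\partial_\mu\mathcal R)-(\partial_\mu\mathcal R+2\pi i\,\mathcal RE)\,\sM_\xc\sA\Big)\mathcal R^{-1}\sM_\xc^{-1}.
\end{equation}
This proves \eqref{comm} for $I=J$. In general, $\sX_{k,I}$ equals $\sX_{k,I\cap J}$ up to $O(1)$ and to operators supported outside $J$, and $\sX_{k,I\cap J}$ commutes with the factors of $\sM_{n,J}$ outside $I\cap J$.
\end{proof}

We now introduce the main object of the paper. Fix $n\ge1$ and decompose $V_n\otimes V_n=\mathbb Ce_0\oplus\cV$ orthogonally. By (R1), $\check R^{nn}(i\eta-2i\eps)$ is positive definite on $\cV$ for small real $\eps$. Its eigenvalue on $e_0$ has a simple zero at $\eps=0$, with positive derivative. Therefore
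\[
\check R^{nn}(i\eta-2i\eps)=S(\eps)\operatorname{diag}(\eps,1)\,S(\eps),
\]
where $S(\eps)$ is block diagonal, positive definite and analytic near $0$. For real $\la$ put
\begin{equation}\label{defA}
\sA_I(\la,\eps)=\chi_n(\la)^{-|I|}\,S(\eps)\,\sM_{\xa,I}\big(\la+\tfrac{i\eta}2-i\eps\big)\,\sM_{\xb,I}\big(\la-\tfrac{i\eta}2+i\eps\big)\,S(\eps)^{-1}.
\end{equation}
By (R2), this matrix is triangular at $\eps=0$:
\begin{equation}\label{defZ}
\sA_I(\la,0)=\begin{pmatrix}1&\sZ_I(\la)^\dagger\\0&\sW_I(\la)\end{pmatrix},\qquad
\sW_I=\chi_n^{-|I|}\,T^{-1}\sM_{n-1,I}\sM_{n+1,I}\,T .
\end{equation}
Here $T:\cV\to V_{n-1}\otimes V_{n+1}$ is a constant weight-preserving isomorphism, and $\sZ_I(\la)$ maps $\cH_I$ to $\cV\otimes\cH_I$.

Let $\mathcal G$ be the real linear span of the Gaussians $e^{-c(\la-\mu)^2}$, $c>0$, $\mu\in\R$. For $f\in\mathcal G$ we write $f^\pm(\la)=f(\la\pm i\eta/2)$, so that $s*(f^++f^-)=f$. We also set
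\[
\sP^h_I(f)=\int_\R\big(f\,a_n|I|-(f^++f^-)\,\sX_{n,I}\big)d\la,\qquad
\sP_I^t(\la)=a_n|I|-\sX_{n-1,I}-\sX_{n+1,I}.
\]

\begin{lemma}\label{lem-Z}
The operator $\sW_I(\la)$ is unitary. For $I<J$ and $f\in\mathcal G$,
\begin{gather}
\sW_{I\cup J}=\sW_J\sW_I,\qquad \sZ_{I\cup J}=\sZ_I+\sW_I^{-1}\sZ_J,\label{Zcoc}\\
i\,\sW_I'\sW_I^{-1}=2\pi\sP^t_I+O(1),\qquad i\,\sW_I^{-1}\sW_I'=2\pi\sP^t_I+O(1),\label{Wdelay}\\
\int f\,\sZ_I^\dagger\sZ_I\,d\la=4\pi\sP_I^h(f)+O(1),\qquad
\int f\,(\sW_I^{-1}\sZ_J)^\dagger\sZ_I\,d\la=O(1).\label{ZZ}
\end{gather}
If moreover $f\ge0$, then
\begin{equation}\label{pauli}
-C\le\sP_I^h(f)\le\int f\,\sP_I^t\,d\la+C .
\end{equation}
\end{lemma}

\begin{proof}
The relations \eqref{Zcoc} will follow from $\sA_{I\cup J}=\sA_J\sA_I$ once $\sW$ is known to be unitary. The relations \eqref{Wdelay} follow from \eqref{defZ}, \eqref{scalar} and \eqref{comm}.

Equation \eqref{RTT} and $\sM(\la)^\dagger=\sM(\bar\la)^{-1}$ imply
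\[
\sA_I(\la,\eps)^\dagger\operatorname{diag}(\eps,1)\,\sA_I(\la,\eps)=\operatorname{diag}(\eps,1).
\]
Write $\partial_\eps\sA_I(\la,0)=\left(\begin{smallmatrix}\alpha&*\\ \gamma&\zeta\end{smallmatrix}\right)$ and expand this identity in $\eps$. We use the $(2,2)$ block at orders $0$ and $1$, the $(2,1)$ block at order $1$, and the $(1,1)$ block at order $2$. They give, in this order,
\begin{equation}\label{orders}
\sW^\dagger\sW=1,\qquad \sZ\sZ^\dagger+\zeta^\dagger\sW+\sW^\dagger\zeta=0,\qquad
\gamma=-\sW\sZ,\qquad \alpha+\alpha^\dagger=-\sZ^\dagger\sZ .
\end{equation}
The $(1,1)$ block of $\sA_{I\cup J}=\sA_J\sA_I$ at order $1$ then gives
\begin{equation}\label{cross}
(\sW_I^{-1}\sZ_J)^\dagger\sZ_I=\alpha_I+\alpha_J-\alpha_{I\cup J}.
\end{equation}

Next compare the derivatives of \eqref{defA} in $\eps$ and in $\la$. At $\eps=0$, with the block diagonal matrix $\sigma=(\partial_\eps S)S^{-1}$, we find
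\begin{equation}\label{deps}
(\partial_\eps\sA)\sA^{-1}=4\pi S\,\tK_\xa(\la+\tfrac{i\eta}2)\,S^{-1}-2\pi a_n|I|+i\sA'\sA^{-1}+\sigma-\sA\sigma\sA^{-1}.
\end{equation}
Its $(1,1)$ block is
\[
\alpha_I=4\pi\bra{e_0}\tK_\xa(\la+\tfrac{i\eta}2)\ket{e_0}-2\pi a_n|I| .
\]
For fixed $I$, the function $\tK$ is analytic and bounded in $|\Im\la|\le\eta/2$, and $\tK(\la)^\dagger=\tK(\bar\la)$. After integrating against $f$, we may therefore shift the contour so that $\tK$ is evaluated on the real axis, where \eqref{scalar} applies:
\[
\int f\alpha_I\,d\la=\int\big(4\pi f^-\sX_{n,I}-2\pi fa_n|I|\big)d\la+O(1).
\]
Together with \eqref{orders}, \eqref{cross} and \eqref{add}, this proves \eqref{ZZ}. The lower bound in \eqref{pauli} follows.

The diagonal blocks of $(\partial_\eps\sA)\sA^{-1}$ are $\alpha$ and $\zeta\sW^{-1}+\gamma\gamma^\dagger$. By \eqref{orders}, adding their adjoints gives $-\sZ^\dagger\sZ$ and $\gamma\gamma^\dagger$. The diagonal blocks of $i\sA'\sA^{-1}$ are $0$ and $2\pi\sP^t_I+O(1)$, and those of $\sigma-\sA\sigma\sA^{-1}$ are $O(1)$. Take the trace of \eqref{deps} over $V_n\otimes V_n$, add the adjoint and integrate against $f$. With $d=(n+1)^2$ we obtain
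\[
\int f\,\big(\tr_\cV\gamma\gamma^\dagger-\sZ^\dagger\sZ\big)d\la
=-4\pi d\,\sP^h_I(f)+4\pi(d-1)\int f\,\sP^t_I\,d\la+O(1).
\]
By \eqref{ZZ}, this becomes
\[
\int f\,\tr_\cV\gamma\gamma^\dagger\,d\la=4\pi(d-1)\Big(\int f\,\sP_I^t\,d\la-\sP_I^h(f)\Big)+O(1).
\]
The left-hand side is nonnegative when $f\ge0$, which is the upper bound in \eqref{pauli}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-dens}]
By \eqref{blocks}, each generator of $\fM$ is within $C/\ell$ of a spatial average of observables of range $\ell$. At fixed $\ell$, two such averages have a commutator $O(1/L)$, so $\fM$ is commutative. By \eqref{add}, the generators are additive in $I$, lie between $0$ and $C|I|$, and are Lipschitz in $\la$ with constant $C|I|$. This gives separability and the existence of the functions $X_n$.

Let $\Gamma_\eps\in\mathcal G$ be the heat kernel at time $\eps$, and define $\rho^t_n=a_n-X_{n-1}-X_{n+1}$. Applying \eqref{pauli} to the translates of $\Gamma_\eps$ shows that
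\[
\rho^h_{n,\eps}=\Gamma_\eps*a_n-(\Gamma_\eps^++\Gamma_\eps^-)*X_n
\]
satisfies $0\le\rho^h_{n,\eps}\le\Gamma_\eps*\rho_n^t$. Moreover $s*\rho^h_{n,\eps}=\Gamma_\eps*(s*a_n-X_n)$. Any weak-$*$ limit point $\rho_n^h$ as $\eps\to0$ therefore satisfies \eqref{duality} and $0\le\rho_n^h\le\rho_n^t$. It is unique because $s*$ is injective.
\end{proof}

\section{Characterization of the Euler-scale dynamics in terms of generalized hydrodynamics}\label{sec-ghd}

The initial profile enters the solution through functions $\Phi_n(\la,\cdot):\R\to\R$, defined for almost every $\la$ by
\begin{equation}\label{Phi}
\Phi_n\Big(\la,\int_0^x\rho_n^t(\la,y)\,dy\Big)=\int_0^x\rho_n(\la,y)\,dy,\qquad x\in\R .
\end{equation}
If the argument on the left does not cover $\R$, we extend $\Phi_n$ continuously by constants. Since $0\le\rho_n\le\rho_n^t$, the function $\Phi_n(\la,\cdot)$ is well defined, nondecreasing and $1$-Lipschitz. We denote by $\fB$ the space of sequences $(Y_n)_{n\ge1}$ of bounded real functions on $\T$ such that $\sup_n\|Y_n\|_{L^1(\T)}<\infty$, and we set $Y_0=0$.

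\begin{theorem}\label{th-main}
Let $\Delta\ge1$ and $m\ge1$. Let $(\omega_L)$ be any sequence of states which has a profile, and define $\Phi_n$ from this profile by \eqref{Phi}.
\begin{enumerate}
\item For each $(x,t)\in\R^2$, the system
\begin{equation}\label{fix}
Y_n=s*\big(\Phi_n(\cdot,\theta_n)+Y_{n-1}+Y_{n+1}\big),\qquad
\theta_n=a_nx-a_n't-Y_{n-1}-Y_{n+1},
\end{equation}
has a unique solution $Y(\cdot,x,t)\in\fB$. Each $Y_n$ is Lipschitz in $(x,t)$.
\item For every $t\in\R$, the evolved states $(\omega_L^{Lt})$ have the profile $X_n(\la,x,t)=\partial_xY_n(\la,x,t)$.
\item The densities of this profile satisfy \eqref{ghd} in the sense of distributions, with velocities $|v_n|\le\pi/\eta$ for which \eqref{bt} and \eqref{veff} hold almost everywhere.
\end{enumerate}
\end{theorem}

\begin{rem}
Among velocities bounded uniformly in $n$ and $\la$, equation \eqref{veff} determines $v_n$ wherever $\rho_n^t\ne0$; this follows from Lemma~\ref{lem-max} below. By Remark~\ref{rem-T}, the theorem gives in particular the law of large numbers for the energy of any macroscopic interval at any macroscopic time.
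\end{rem}

The first corollary is the solution of the partitioning protocol proposed in \cite{BCDF,CDY}, in the form given for this regime in \cite{PDCBF}.

\begin{corollary}\label{cor-junction}
Let $\omega$ agree on the negative and on the positive half-line with two states, each ergodic under some translation. Let $\vartheta^-_n(\la)$ and $\vartheta_n^+(\la)$ be their filling functions $\rho_n/\rho_n^t$, with $0/0=0$. For $t>0$, the profile of $(\omega^{Lt})$ depends only on $x/t$. Almost everywhere,
\[
\rho_n=\vartheta_n^-\rho_n^t\quad\text{where }x/t<v_n,\qquad
\rho_n=\vartheta_n^+\rho_n^t\quad\text{where }x/t>v_n .
\]
\end{corollary}

On a ring of $L$ sites we define the Hamiltonian in the gauge (R3). In the antiperiodic case, the last bond is twisted by the spin flip. Profiles are defined by \eqref{lln} with $I\subset[0,1)$.

\begin{corollary}\label{cor-ring}
Suppose that a sequence of states of the periodic or antiperiodic rings has a profile. Then it has one at time $Lt$ for every $t$, obtained by applying \eqref{fix} to the $1$-periodic extension of the initial profile.
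\end{corollary}

The remainder of this section contains the proofs. We start with uniqueness, for which a maximum principle in the string length replaces the contraction estimate of \cite{HD}.

\begin{lemma}\label{lem-max}
If $w\in\fB$ satisfies $0\le w_n\le s*(w_{n-1}+w_{n+1})$ for all $n\ge1$, then $w=0$. Consequently, if $Y,\tilde Y\in\fB$ solve \eqref{fix} at $(x,t)$ and $(\tilde x,\tilde t)$ respectively, and if $\tilde x-x\ge v_*|\tilde t-t|$, then $Y\le\tilde Y$.
\end{lemma}

\begin{proof}
The numbers $d_n=\int_\T w_n$ satisfy $2d_n\le d_{n-1}+d_{n+1}$. A bounded convex sequence is nonincreasing, and $d_0=0$, so $d_n=0$ for all $n$.

The function $(y,z)\mapsto\Phi_n(\la,y-z)+z$ is nondecreasing in both variables and $1$-Lipschitz in $z$. By \eqref{an}, $a_nx-a_n't\le a_n\tilde x-a_n'\tilde t$. The first statement thus applies to $w_n=(Y_n-\tilde Y_n)_+$.
\end{proof}

We now fix $n$ and two real functions $g,\varphi\in C_c^\infty(\R)$, and we put $\Omega=\operatorname{supp}g$. For an operator-valued function $\sF$, let
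\[
\|\sF\|_\Omega^2=\sup_{\|\psi\|=1}\int_\Omega\|\sF(\la)\psi\|^2d\la .
\]
This norm is stable under multiplication on the left by bounded operator functions, and on the right by bounded operators which do not depend on $\la$.

\begin{lemma}\label{lem-est}
For all intervals $I,J$ of $\Z$ and real $\mu$,
\[
\|\sZ_J\|_\Omega\le C|J|^{1/2},\qquad \|\sZ_J'\|_\Omega\le C|J|^{3/2},\qquad
\big\|[\sX_{k,I}(\mu),\sZ_J]\big\|_\Omega\le C|J|^{1/2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{ZZ} with a Gaussian $f\ge1_\Omega$. By \eqref{Zcoc} and the Leibniz rule,
\[
\sZ_J'=\sum_{j\in J}\sW_{J\cap(-\infty,j)}^{-1}\Big(\sZ_j'+(\sW_j^{-1})'\,\sZ_{J\cap(j,\infty)}\Big),
\]
which gives the second bound.

For the third one, suppose first that $I=J$. Formula \eqref{commexact} also holds for $\sA=\sA_J(\la,0)$, with
\[
\mathcal R=S\,R_{\xc\xb}(\mu-\la+\tfrac{i\eta}2)\,R_{\xc\xa}(\mu-\la-\tfrac{i\eta}2)\,S^{-1}.
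\]
By (R1), $\mathcal R^{\pm1}$ and $\partial_\mu\mathcal R$ are bounded numerical matrices. The operators $E$ and $\sM_\xc$ are bounded and do not depend on $\la$. Take the adjoint of \eqref{commexact} and expand it in the auxiliary indices. Each component of $[\sX_{k,J}(\mu),\sZ_J(\la)]$ is then a sum of a bounded number of terms $c(\la)E_1Q(\la)E_2$. Here $c$ is a bounded scalar function, $E_1$ and $E_2$ are $O(1)$ and independent of $\la$, and $Q$ is either $1$, an entry of $\sW_J^\dagger$, or a component of $\sZ_J$. The bound follows from the first one.

In general, \eqref{add} allows us to replace $I$ by $I\cap J$, since its error does not depend on $\la$. Split $J$ as $J_1<J_2<J_3$ with $J_2=I\cap J$. Then
\[
[\sX_{k,J_2},\sZ_J]=\sW_{J_1}^{-1}\big([\sX_{k,J_2},\sZ_{J_2}]+[\sX_{k,J_2},\sW_{J_2}^{-1}]\,\sZ_{J_3}\big),
\]
and we conclude by the previous case and \eqref{comm}.
\end{proof}

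The next lemma states that the auxiliary spin becomes polarized when it crosses a long stretch of up spins. Let $P_\ell$ project on the state with all spins up in $[1,\ell]$. Let $\Pi$ project on the states in which site $1$ is up and the auxiliary vector is $\ket{0,0}\in\cV$.

\begin{lemma}\label{lem-pol}
There is a closed discrete set $\mathcal E_n\subset\R$ such that $\|(1-\Pi)\,\sW_{[1,\ell]}(\la)^{-1}P_\ell\|\to0$ as $\ell\to\infty$, uniformly on compact subsets of $\R\setminus\mathcal E_n$.
\end{lemma}

\begin{proof}
Let $1\le p\le k$. The real-analytic function $|\bra{p,0}R^{km}(\la)\ket{p,0}|^2$ is at most $1$. Suppose that it is identically $1$. Then $\sum_jr_j(\la)U_j\ket{p,0}$ stays on a fixed line. The $r_j$ are linearly independent and the $U_j$ have orthogonal ranges, so $\ket{p,0}$ lies in a single Clebsch--Gordan component. This is impossible, because the vector of the same weight in the top component has nonzero coefficients on both $\ket{p,0}$ and $\ket{p-1,1}$. The function is therefore less than $1$ outside a discrete set. Let $\mathcal E_n$ be the union of these sets for $k=n\pm1$.

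Apply $\sM_{k,[1,\ell]}^{-1}$ to $\ket p\otimes\ket{0,\ldots,0}$. Its factors act on the sites $\ell,\ell-1,\ldots,1$ in turn. Each of them either keeps $p$ and leaves the site up, or lowers $p$ and records the change in the site. Different histories give orthogonal vectors. Thus $p$ follows a nonincreasing Markov chain whose holding probabilities are the functions above. With probability tending to $1$, locally uniformly outside $\mathcal E_n$, it reaches $0$ within $\ell/2$ steps, and the remaining sites stay up. Apply this argument first to $\sM_{n-1}^{-1}$, and then to $\sM_{n+1}^{-1}$ on the remaining half of the interval. The result follows from \eqref{defZ}, since $T$ preserves weights.
\end{proof}

We can now define the conserved operators. Let $B$ be a positive integer and $\Lambda=L[-B,B)$. On $L^2(\R;\cV\otimes\cH_\Lambda)$ consider the self-adjoint operator
\[
D=\frac1{2\pi iL}\,\partial_\la .
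\]
Put $u_t(\la)=\chi_n(\la)^{-BL}e^{-2\pi iLt\,a_n(\la)}$ and
\begin{equation}\label{defC}
\sF_t=L^{-1/2}g\,u_t\,\sZ_\Lambda:\ \cH_\Lambda\to L^2(\R;\cV\otimes\cH_\Lambda),\qquad
\sC_t=\sF_t^\dagger\,\varphi(D)\,\sF_t .
\end{equation}
The operator $\sC_t$ is self-adjoint, commutes with $\sN_\Lambda$, and is bounded uniformly in $L$ by Lemma~\ref{lem-est}. For $|x|\le B$ we also put
\[
\Theta_{x,t}(\la)=-Ba_n(\la)-t\,a_n'(\la)+L^{-1}\sP^t_{L[-B,x)}(\la).
\]
By \eqref{add}, $\Theta_{x,t}'$ is bounded uniformly in $L$. By \eqref{Wdelay},
\begin{equation}\label{freq}
D\big(u_t\sW_{L[-B,x)}^{-1}\big)=\big(\Theta_{x,t}+O(L^{-1})\big)\,u_t\sW_{L[-B,x)}^{-1}.
\end{equation}

\begin{proposition}\label{prop-static}
The sequence $\sC_t$ defines an element of $\fM$. Its value on a profile $X$ is
\begin{equation}\label{value}
4\pi\int d\la\;g^2\int_{-B}^B\varphi(\hat\theta_n)\,\rho_n^h\,dx,\qquad
\hat\theta_n=a_nx-a_n't-\int_{-B}^x(X_{n-1}+X_{n+1})\,dy .
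\end{equation}
\end{proposition}

\begin{proof}
Cut $[-B,B)$ into intervals $J_j=[x_j,x_j+\kappa)$. By \eqref{Zcoc}, $\sF_t=\sum_j\sF^{(j)}$ with
\[
\sF^{(j)}=L^{-1/2}g\,u_t\,\sW_{L[-B,x_j)}^{-1}\sZ_{LJ_j}.
\]
Below, $o(1)$ refers to the limit $L\to\infty$ at fixed $\kappa$. Equation \eqref{freq} and the first two bounds of Lemma~\ref{lem-est} give
\[
\|(D-\Theta_{x_j,t})\sF^{(j)}\|_\Omega\le C\kappa^{3/2}+o(1).
\]
We apply \eqref{A1} and sum over the $2B/\kappa$ intervals:
\begin{equation}\label{riemann}
\sC_t=\sum_{i,j}\int\sF^{(i)\dagger}\,\varphi(\Theta_{x_j,t})\,\sF^{(j)}\,d\la+O(\kappa^{1/2})+o(1).
\end{equation}

For $f\in C_c(\R)$, the sequence $\int f\,\sF^{(i)\dagger}\sF^{(j)}d\la$ belongs to $\fM$, and its value on $X$ is
\begin{equation}\label{orth}
4\pi\,\delta_{ij}\int d\la\,fg^2\int_{J_j}\rho_n^h\,dx .
\end{equation}
To see this, first replace $fg^2$ by an element of $\mathcal G$. The case $i=j$ is then the first relation in \eqref{ZZ}, combined with \eqref{duality}. For $i>j$, apply the second relation with $I=LJ_j$, once with $J=L[x_{j+1},x_{i+1})$ and once with $J=L[x_{j+1},x_i)$, and subtract. The case $i<j$ is the adjoint one. Now fix a Gaussian $f_0$. Since $\mathcal G$ is a dense subalgebra of $C_0(\R)$, for every $\eps>0$ there is $f_1\in\mathcal G$ with $|fg^2-f_1|\le\eps f_0$. By the Cauchy--Schwarz inequality and \eqref{ZZ}, replacing $fg^2$ by $f_1$ costs $O(\eps)$, uniformly in $L$. This proves \eqref{orth}.

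The function $\la\mapsto\varphi(\Theta_{x_j,t}(\la))$ is Lipschitz, uniformly in $L$. It can thus be approximated on $\Omega$, uniformly in $L$, by finite sums $\sum_lf_l(\la)O_l$. Here $(f_l)$ is a partition of unity and $O_l=\varphi(\Theta_{x_j,t}(\la_l))$. The sequence $O_l$ is the element of $\fM$ with value $\varphi(\hat\theta_n(\la_l,x_j))$.

By \eqref{comm} and the third bound of Lemma~\ref{lem-est}, $\|[O,\sF^{(j)}]\|_\Omega\to0$ for every generator $O$ of $\fM$. The same then holds for $O_l$, by polynomial approximation of $\varphi$. We may therefore move $O_l$ to the right of $\sF^{(j)}$ and use \eqref{orth}. Hence the double sum in \eqref{riemann} belongs to $\fM$, with value
\[
4\pi\sum_j\int d\la\,g^2\,\varphi\big(\hat\theta_n(\la,x_j)\big)\int_{J_j}\rho_n^h\,dx .
\]
As $\kappa\to0$, this tends to \eqref{value} uniformly in $X$.
\end{proof}

\begin{proposition}\label{prop-dyn}
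Suppose that $\Omega\cap\mathcal E_n=\emptyset$. Given $A>0$ and $t\in\R$, for every sufficiently large $B$,
\[
\lim_{L\to\infty}\big\|\big(e^{iLtH_\Lambda}\,\sC_t\,e^{-iLtH_\Lambda}-\sC_0\big)\psi\big\|=0,
\]
uniformly over the unit vectors $\psi\in\cH_\Lambda$ whose spins outside $L[-A,A]$ are all up.
\end{proposition}

\begin{proof}
Write $\sA_j(\la)=\sA_{\{j\}}(\la,0)$. The Yang--Baxter equation gives
\[
\sA_{j+1}(\la-\mu)\sA_j(\la)\,\check R^{mm}_{j,j+1}(\mu)=\check R^{mm}_{j,j+1}(\mu)\,\sA_{j+1}(\la)\sA_j(\la-\mu).
\]
Its derivative at $\mu=0$ is Sutherland's relation \cite{Sut},
\[
i[h_{j,j+1},\sA_{j+1}\sA_j]=\sA_{j+1}\sA_j'-\sA_{j+1}'\sA_j .
\]
The sum over $j$ telescopes. If $l$ and $r$ are the first and last sites of $\Lambda$, then
\[
[H_\Lambda,\sA_\Lambda]=\sA_\Lambda\,(-i\sA_l^{-1}\sA_l')-(-i\sA_r'\sA_r^{-1})\,\sA_\Lambda .
\]
Both brackets have a vanishing first column. The adjoint of the $(1,2)$ block therefore reads
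\begin{equation}\label{HZ}
\sZ_\Lambda H_\Lambda=(H_\Lambda+\sB-2\pi a_n)\,\sZ_\Lambda+y_l+\sW_\Lambda^{-1}y_r,\qquad
\sB=2\pi a_n-i\sW_l^{-1}\sW_l' .
\end{equation}
The maps $y_l(\la),y_r(\la):\cH_\Lambda\to\cV\otimes\cH_\Lambda$ act on a single site and preserve the weight. Their matrix elements are smooth in $\la$ and independent of $L$. The operator $\sB(\la)$ is self-adjoint. Let $\Pi$ and $P_\ell$ be as in Lemma~\ref{lem-pol}, translated to the left end of $\Lambda$. Since $\sW_l\Pi=\chi_n^{-1}\Pi$, we have $\sB\Pi=0$ for all $\la$, and hence $\sB'\Pi=0$.

The vector $\psi$ lies in the sector $\sN_\Lambda\le m(2AL+1)$. Let $\tilde\psi$ be any unit vector in this sector. For $|\tau|\le L|t|$ put $\psi_\tau=e^{-i\tau H_\Lambda}\psi$ and $G=\sF_{\tau/L}\psi_\tau$. By \eqref{HZ},
\[
i\partial_\tau G=(H_\Lambda+\sB)\,G+L^{-1/2}(G_l+G_r),
\]
where $G_l=g\,u_{\tau/L}\,y_l\psi_\tau$ and $G_r=g\,u_{\tau/L}\sW_\Lambda^{-1}y_r\psi_\tau$. Define $\tilde G,\tilde G_l,\tilde G_r$ from $\tilde\psi$ in the same way. The functions $G$ and $\tilde G$ are bounded in $L^2$, and $H_\Lambda$ commutes with $D$. Thus
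\begin{equation}\label{deriv}
\big|\partial_\tau\langle\tilde G,\varphi(D)G\rangle\big|
\le C\big\|[\varphi(D),\sB]G\big\|
+CL^{-1/2}\sum_{j\in\{l,r\}}\big(\|\varphi(D)G_j\|+\|\varphi(D)\tilde G_j\|\big).
\end{equation}

We first show that the frequencies of the boundary terms lie outside the support of $\varphi$. By \eqref{freq},
\[
(D-\Theta_{-B,\tau/L})\,G_l=O(L^{-1}),\qquad (D-\Theta_{B,\tau/L})\,G_r=O(L^{-1}).
\]
Since $a_n$ is bounded below on $\Omega$, the scalar $\Theta_{-B,\tau/L}=-Ba_n-a_n'\tau/L$ lies to the left of $\operatorname{supp}\varphi$ for large $B$. The vector $G_r(\la)$ lies in the sector $\sN_\Lambda\le m(2AL+1)+n$, which $\Theta_{B,\tau/L}$ preserves. On that sector, \eqref{dilute} with $\ell=\lceil\sqrt B\rceil$ gives
\[
\Theta_{B,\tau/L}\ge Ba_n-C|t|-C(1+A)\sqrt B,
\]
with $C$ independent of $B$ and $L$. For large $B$ this lies to the right of $\operatorname{supp}\varphi$. Fix such a $B$, also larger than $A+v_*|t|+1$. Then \eqref{A1} gives $\varphi(D)G_j=O(L^{-1})$. The same argument applies to $\tilde G_j$, so the last term of \eqref{deriv} is $O(L^{-3/2})$.

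By \eqref{A2} and $\sB'\Pi=0$, the first term of \eqref{deriv} is at most $CL^{-1}\|(1-\Pi)G\|+CL^{-2}$. Let $I$ consist of the first $\ell$ sites of $\Lambda$, and write $\sZ_\Lambda=\sZ_I+\sW_I^{-1}\sZ_{\Lambda\setminus I}$. At fixed $\ell$, the contribution of $\sZ_I$ to $G$ tends to zero as $L\to\infty$. The state with all spins up is stationary, so \eqref{LR} gives $\|(1-P_\ell)\psi_\tau\|\to0$, uniformly in $\tau$ and $\psi$. Since $P_\ell$ commutes with $\sZ_{\Lambda\setminus I}$,
\[
\limsup_{L\to\infty}\ \sup_{\tau,\psi}\|(1-\Pi)G\|\le C\sup_{\la\in\Omega}\|(1-\Pi)\sW_I(\la)^{-1}P_\ell\| .
\]
By Lemma~\ref{lem-pol}, the right-hand side tends to zero as $\ell\to\infty$.

The derivative in \eqref{deriv} is therefore $o(L^{-1})$, uniformly. Integrating from $0$ to $Lt$ shows that
\[
\big\langle\tilde\psi,\big(e^{iLtH_\Lambda}\sC_te^{-iLtH_\Lambda}-\sC_0\big)\psi\big\rangle\to0
\]
uniformly in $\psi$ and $\tilde\psi$. The operator in brackets preserves the sector, so the supremum over $\tilde\psi$ gives the statement.
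\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Uniqueness in item 1 follows from Lemma~\ref{lem-max}. Let $X$ be the initial profile.

We first treat truncated initial data. Let $\omega_{A,L}$ be the restriction of $\omega_L$ to $L[-A,A]$, extended by up spins. By \eqref{add} and \eqref{dilute}, this sequence has the profile $X^A=1_{[-A,A]}X$. Let $\rho_n^A$ and $\Phi_n^A$ be the associated functions. Fix $t$. Along any free ultrafilter, $\omega_{A,L}^{Lt}$ converges to a state of $\fM$, that is, to a probability measure $\mathbb P$ on profiles. By \eqref{LR} and \eqref{dilute}, $\mathbb P$-almost every profile $\tilde X$ vanishes for $|x|>A+v_*|t|$.

For $B>A+v_*|t|+1$, we may compute $\omega_{A,L}^{Lt}$ with $H_\Lambda$, up to an error which tends to zero in norm. Indeed, the omitted bonds annihilate pairs of up spins, and by \eqref{LR} the end spins of $\Lambda$ stay up except with probability exponentially small in $L$. The claim follows from Duhamel's formula.

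Choose $n,g,\varphi$ with $\Omega\cap\mathcal E_n=\emptyset$, take $B$ large, and let $c_0$ be the value of $\sC_0$ on $X^A$. By Proposition~\ref{prop-static}, $\omega_{A,L}((\sC_0-c_0)^2)\to0$. The state $\omega_{A,L}$ is a mixture of vectors to which Proposition~\ref{prop-dyn} applies, so
\[
\omega_{A,L}^{Lt}\big((\sC_t-c_0)^2\big)\to0 .
\]
Thus $\sC_t$ takes the value $c_0$ on almost every $\tilde X$.

For $B$ large, the limits $\pm B$ in \eqref{value} can be replaced by $\pm\infty$ for both profiles. Since $\partial_x\hat\theta_n=\rho_n^t$ and $\hat\theta_n\to\pm\infty$ as $x\to\pm\infty$, we have $\int\varphi(\hat\theta_n)\rho_n^t\,dx=\int\varphi$. Subtracting the contribution of the holes, we find that
\[
\int d\la\,g^2\int\varphi(\hat\theta_n)\,\rho_n\,dx
\]
is the same for $(\tilde X,t)$ and for $(X^A,0)$. Let $(n,g,\varphi)$ run over a countable determining family. Almost surely, for all $n$ and almost all $\la$, the image of the measure $\rho_n\,dx$ under $x\mapsto\hat\theta_n$ is then the same in the two cases.

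The map $x\mapsto\hat\theta_n$ is nondecreasing, and $\rho_n\le\rho_n^t$ vanishes almost everywhere on its level sets. The distribution function of the image measure at the point $\hat\theta_n(x)$ is therefore $\int_{-\infty}^x\rho_n\,dy$. Put
\[
Y_n^A(\la,x,t)=\int_{-\infty}^x\tilde X_n\,dy-\int_{-\infty}^0X_n^A\,dy,
\]
and define $\theta_n$ from $Y^A$ as in \eqref{fix}. It equals $\hat\theta_n$ minus the value of $\hat\theta_n$ for $X^A$ at $x=t=0$. In view of \eqref{Phi}, the equality of the two distribution functions becomes
\[
\int_{-\infty}^x\tilde\rho_n\,dy-\int_{-\infty}^0\rho_n^A\,dy=\Phi_n^A\big(\la,\theta_n(\la,x,t)\big).
\]
Integrating \eqref{Xrho} in $x$ now shows that $Y^A$ belongs to $\fB$ and solves \eqref{fix} with $\Phi^A$ in place of $\Phi$. By Lemma~\ref{lem-max}, $\mathbb P$ is a point mass which does not depend on the ultrafilter. Hence $(\omega_{A,L}^{Lt})$ has the profile $\partial_xY^A$.

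We next let $A\to\infty$. The functions $Y_n^A$ are Lipschitz in $x$, uniformly in $A$, and Lemma~\ref{lem-max} gives
\begin{equation}\label{cone}
Y^A(\la,x-v_*|t_1|,t)\le Y^A(\la,x,t+t_1)\le Y^A(\la,x+v_*|t_1|,t).
\end{equation}
They are therefore uniformly Lipschitz in $t$. Since $Y_n^A(\la,x,0)=\int_0^xX_n^A\,dy$, we also get
\[
|Y_n^A(\la,x,t)|\le\int_{|y|\le|x|+v_*|t|}X_n(\la,y)\,dy .
\]
By \eqref{fix} they are equicontinuous in $\la$, so a subsequence converges locally uniformly for every $n$. Moreover $\Phi_n^A(\la,\cdot)\to\Phi_n(\la,\cdot)$ locally uniformly. By dominated convergence, the limit $Y$ solves \eqref{fix}. It belongs to $\fB$ by the last bound and \eqref{Xrho}. This proves item 1.

For fixed $I$ and $t$, and for all large $A$, \eqref{LR} shows that $\omega_L^{Lt}$ and $\omega_{A,L}^{Lt}$ agree asymptotically on bounded sequences of observables supported in $LI$. Item 2 follows.

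It remains to prove item 3. Put $j_n=-\partial_t\theta_n$ and $\vartheta_n=(\partial_\theta\Phi_n)(\la,\theta_n)$, using a Borel version of the derivative with values in $[0,1]$. The chain rule for Lipschitz functions gives, almost everywhere,
\begin{equation}\label{chain}
\partial_x\Phi_n(\la,\theta_n)=\vartheta_n\rho_n^t,\qquad \partial_t\Phi_n(\la,\theta_n)=-\vartheta_nj_n .
\end{equation}
Comparing the $x$-derivative of \eqref{fix} with \eqref{Xrho} shows that $\rho_n=\vartheta_n\rho_n^t$. The $t$-derivative gives $-\partial_tY_n=s*(a_n'-(1-\vartheta_n)j_n)$. By \eqref{an}, it follows that
\begin{equation}\label{jeq}
j_n=\delta_{n,m}\,s'+s*\big((1-\vartheta_{n-1})j_{n-1}+(1-\vartheta_{n+1})j_{n+1}\big),\qquad j_0=0 .
\end{equation}
By \eqref{cone}, $|\partial_tY_n|\le v_*\partial_xY_n$, so that $j\in\fB$. Since $|s'|\le(\pi/\eta)s$, equations \eqref{bt} and \eqref{jeq} show that Lemma~\ref{lem-max} applies to the negative parts of $(\pi/\eta)\rho_n^t\pm j_n$. Hence $j_n=v_n\rho_n^t$ with $|v_n|\le\pi/\eta$, and \eqref{jeq} is \eqref{veff}. Finally, \eqref{ghd} is the equality of the mixed derivatives in \eqref{chain}.
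\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-junction}]
By Remark~\ref{rem-ex}, the constant sequence $\omega$ has a profile, and
\[
\Phi_n(\la,\theta)=\vartheta_n^-\min(\theta,0)+\vartheta_n^+\max(\theta,0).
\]
By uniqueness in \eqref{fix}, $Y_n$ and $\theta_n$ are positively homogeneous of degree one in $(x,t)$. Euler's identity gives $\theta_n=\rho_n^t\,(x-tv_n)$. The statement follows from $\rho_n=(\partial_\theta\Phi_n)(\la,\theta_n)\,\rho_n^t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ring}]
By (R3), flipping all the spins of $I$ conjugates $\sM_{n,I}(\la)$ by a unitary matrix on the auxiliary space, whose $\la$-derivative is bounded. By \eqref{scalar}, this changes $\sX_{n,I}$ by $O(1)$, so it leaves profiles unchanged.

Consider an arc of length $3/4$. In the antiperiodic case, if it contains the twisted bond, flip the spins on one side of that bond. The interaction on the arc is then that of the infinite chain. Extend the restricted state to $\Z$ by translated copies of the ring state, so that it has the periodically extended profile. The bound \eqref{LR} also holds on the ring, after enlarging $v_*$ if necessary. For $|t|\le1/(8v_*)$, the two evolutions therefore agree asymptotically on the middle third of the arc. Theorem~\ref{th-main} gives the statement for these times. By item 2 of that theorem, the maps $X\mapsto X(\cdot,\cdot,t)$ form a flow, and iteration gives the statement for all $t$.
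\end{proof}

\section{Conclusion}

We have derived generalized hydrodynamics from the unitary dynamics of the integrable XXZ chains with $\Delta\ge1$. The densities of strings and holes are defined and nonnegative in every state (Theorem~\ref{th-dens}). Their evolution on the Euler scale depends only on their initial values and is given by the fixed-point problem \eqref{fix} (Theorem~\ref{th-main}). The evolution is the same for periodic and antiperiodic boundary conditions.

Three questions are not settled here. First, the theorem concerns the conserved densities. It does not assert that all local observables relax to a generalized Gibbs ensemble. Second, the charges $\sX_n$ are even under the spin flip, so the magnetization profile requires the additional sign variable of \cite{PDCBF}, whose evolution we have not derived. Third, for $|\Delta|<1$ only some of the auxiliary representations are unitary. The construction of Section~\ref{sec-dens} would have to be adapted to the string content of that regime.

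\appendix

\section{Functions of the operator \texorpdfstring{$D$}{D}: two estimates}

Let $\mathcal K$ be a finite-dimensional Hilbert space, and let $D=(2\pi iL)^{-1}\partial_\la$ act on $L^2(\R;\mathcal K)$. We need the following standard semiclassical estimates, with constants independent of $\mathcal K$.

\begin{lemma}
Let $\varphi\in C_c^\infty(\R)$ and $G\in C_c^1(\R;\mathcal K)$. Let $\Theta(\la)$ and $\sB(\la)$ be smooth operator functions on $\mathcal K$, with $\Theta(\la)$ self-adjoint. Then, with $C$ depending only on $\varphi$,
\begin{align}
\|\varphi(D)G-\varphi(\Theta)G\|&\le C\big(\|(D-\Theta)G\|+L^{-1}\|\Theta'\|_\infty\|G\|\big),\label{A1}\\
\|[\varphi(D),\sB]G\|&\le C\big(L^{-1}\|\sB'G\|+L^{-2}\|\sB''\|_\infty\|G\|\big).\label{A2}
\end{align}
\end{lemma}

\begin{proof}
Write $\varphi(y)=\int\hat\varphi(k)e^{iky}dk$, where $\hat\varphi$ decreases rapidly. Duhamel's formula gives
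\[
e^{ikD}G-e^{ik\Theta}G=i\int_0^ke^{i(k-p)D}(D-\Theta)\,e^{ip\Theta}G\,dp .
\]
Since $\|(e^{ip\Theta})'\|\le|p|\,\|\Theta'\|_\infty$, the integrand has norm at most $\|(D-\Theta)G\|+|p|L^{-1}\|\Theta'\|_\infty\|G\|$. Integrating against $\hat\varphi$ proves \eqref{A1}.

The operator $e^{ikD}$ is the translation by $k/(2\pi L)$, so that
\[
[e^{ikD},\sB]=e^{ikD}\big(\sB(\la)-\sB(\la-\tfrac k{2\pi L})\big).
\]
Taylor's formula and integration against $\hat\varphi$ give \eqref{A2}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} A.~Aggarwal and M.~Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.
\bibitem{Ara} H.~Araki, \emph{Gibbs states of a one dimensional quantum lattice}, Comm. Math. Phys. \textbf{14} (1969), 120.
\bibitem{BCDF} B.~Bertini, M.~Collura, J.~De~Nardis and M.~Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. \textbf{117} (2016), 207201.
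\bibitem{BDS} C.~Boldrighini, R.~L.~Dobrushin and Yu.~M.~Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. \textbf{31} (1983), 577.
\bibitem{BPP} M.~Borsi, B.~Pozsgay and L.~Pristy\'ak, \emph{Current operators in Bethe ansatz and generalized hydrodynamics: an exact quantum-classical correspondence}, Phys. Rev. X \textbf{10} (2020), 011054.
\bibitem{CDY} O.~A.~Castro-Alvaredo, B.~Doyon and T.~Yoshimura, \emph{Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X \textbf{6} (2016), 041065.
\bibitem{CP} V.~Chari and A.~Pressley, \emph{Quantum affine algebras}, Comm. Math. Phys. \textbf{142} (1991), 261.
\bibitem{CS} D.~A.~Croydon and M.~Sasada, \emph{Generalized hydrodynamic limit for the box-ball system}, Comm. Math. Phys. \textbf{383} (2021), 427; arXiv:2003.06526.
\bibitem{DH} B.~Doyon and F.~H\"ubner, \emph{Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets}, arXiv:2307.09307.
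\bibitem{DSY} B.~Doyon, H.~Spohn and T.~Yoshimura, \emph{A geometric viewpoint on generalized hydrodynamics}, Nucl. Phys. B \textbf{926} (2018), 570.
\bibitem{FNRW} P.~A.~Ferrari, C.~Nguyen, L.~T.~Rolla and M.~Wang, \emph{Soliton decomposition of the box-ball system}, arXiv:1806.02798.
\bibitem{HD} F.~H\"ubner and B.~Doyon, \emph{Existence and uniqueness of solutions to the generalized hydrodynamics equation}, arXiv:2411.04922.
\bibitem{IMP} E.~Ilievski, M.~Medenjak and T.~Prosen, \emph{Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain}, Phys. Rev. Lett. \textbf{115} (2015), 120601.
\bibitem{IQDB} E.~Ilievski, E.~Quinn, J.~De~Nardis and M.~Brockmann, \emph{String-charge duality in integrable lattice models}, J. Stat. Mech. (2016), 063101; arXiv:1512.04454.
\bibitem{Jim} M.~Jimbo, \emph{A $q$-difference analogue of $U(\mathfrak g)$ and the Yang--Baxter equation}, Lett. Math. Phys. \textbf{10} (1985), 63.
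\bibitem{KR} A.~N.~Kirillov and N.~Yu.~Reshetikhin, \emph{Exact solution of the integrable XXZ Heisenberg model with arbitrary spin I}, J. Phys. A \textbf{20} (1987), 1565.
\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin and E.~K.~Sklyanin, \emph{Yang--Baxter equation and representation theory I}, Lett. Math. Phys. \textbf{5} (1981), 393.
\bibitem{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. \textbf{28} (1972), 251.
\bibitem{NOS} B.~Nachtergaele, Y.~Ogata and R.~Sims, \emph{Propagation of correlations in quantum lattice systems}, J. Stat. Phys. \textbf{124} (2006), 1.
\bibitem{NT} G.~Niccoli and V.~Terras, \emph{Antiperiodic XXZ chains with arbitrary spins: Complete eigenstate construction by functional equations in separation of variables}, Lett. Math. Phys. \textbf{105} (2015), 989; arXiv:1411.6488.
\bibitem{PDCBF} L.~Piroli, J.~De~Nardis, M.~Collura, B.~Bertini and M.~Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: non-ballistic behavior and correlation functions}, Phys. Rev. B \textbf{96} (2017), 115124; arXiv:1706.00413.
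\bibitem{Poz} B.~Pozsgay, \emph{Algebraic construction of current operators in integrable spin chains}, Phys. Rev. Lett. \textbf{125} (2020), 070602.
\bibitem{Pro} T.~Prosen, \emph{Open XXZ spin chain: nonequilibrium steady state and a strict bound on ballistic transport}, Phys. Rev. Lett. \textbf{106} (2011), 217206.
\bibitem{RW} G.~A.~Raggio and R.~F.~Werner, \emph{Quantum statistical mechanics of general mean field systems}, Helv. Phys. Acta \textbf{62} (1989), 980.
\bibitem{Smi} F.~T.~Smith, \emph{Lifetime matrix in collision theory}, Phys. Rev. \textbf{118} (1960), 349.
\bibitem{Sut} B.~Sutherland, \emph{Two-dimensional hydrogen bonded crystals without the ice rule}, J. Math. Phys. \textbf{11} (1970), 3183.
\bibitem{Tak} M.~Takahashi, \emph{Thermodynamics of one-dimensional solvable models}, Cambridge University Press, 1999.
\end{thebibliography}

\end{document}
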